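\documentclass[11pt]{article}
\usepackage[margin=0.75in]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title{High Girth Designs at the Decomposition Threshold via Acyclic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for all $q>r\ge 2$, the minimum degree threshold for $K_q^r$-decompositions of arbitrarily large girth equals the threshold for ordinary $K_q^r$-decompositions. This was known only for triangles. The result contains the High Girth Existence Theorem of Delcourt and Postle and answers a question of theirs. It follows from a general transference theorem, which also applies to quasirandom hypergraphs.
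\end{abstract}

\section{Introduction}

\subsection{High Girth Steiner Systems}

A \emph{$K_q^r$-decomposition} of an $r$-uniform hypergraph (\emph{$r$-graph}) $G$ is a partition of its edges into copies of $K_q^r$, the complete $r$-graph on $q$ vertices. When $G=K_n^r$, this is an \emph{$(n,q,r)$-Steiner system}. A decomposition can exist only if $G$ is \emph{divisible}, meaning that $\binom{q-i}{r-i}$ divides the degree of every $i$-set for $0\le i<r$. Keevash~\cite{K14} proved that all large divisible complete $r$-graphs have decompositions. Other proofs were given by Glock, K\"uhn, Lo, and Osthus~\cite{GKLO16} and by Delcourt and Postle~\cite{DPI}.

The \emph{girth} of a family of $q$-sets is the least $i\ge2$ such that some $i$ of them span at most $(q-r)i+r$ vertices. In 1973, Erd\H{o}s~\cite{E73} conjectured that Steiner triple systems of arbitrarily large girth exist for all large admissible orders. After approximate solutions in~\cite{BW19,GKLO20}, this was proved by Kwan, Sah, Sawhney, and Simkin~\cite{KSSS}. For general $q$ and $r$, the approximate solutions in~\cite{DP22,GJKKL} were followed by the exact one.

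\begin{thm}[Delcourt and Postle~\cite{DPII}]\label{thm:DP}
For all $q>r\ge2$ and $g$, if $n$ is large enough and $K_n^r$ is divisible, then there is an $(n,q,r)$-Steiner system of girth at least $g$.
\end{thm}

\subsection{Decomposition Thresholds}

Write $\delta(G)$ and $\Delta(G)$ for the least and greatest degree of an $(r-1)$-set in $G$. The \emph{decomposition threshold} $\delta_q^r$ is the infimum of all $d$ such that every large divisible $r$-graph $G$ with $\delta(G)\ge d\cdot v(G)$ has a $K_q^r$-decomposition.

The recent proof of Nash-Williams' Conjecture~\cite{DPNW} gives $\delta_3^2=3/4$. For $q\ge 4$ the value of $\delta_q^2$ is unknown. It exceeds $1-\frac1{q+1}$ by~\cite{DHLP2} and is at most $1-\frac1{100q}$ by~\cite{GKLMO,M19}. For fixed $r\ge3$, the results of~\cite{DLP,HP} give $\delta_q^r\le 1-q^{-(r-1)-o(1)}$.

Delcourt and Postle~\cite{DPII} note that their proof extends to hosts with $\delta(G)\ge(1-\varepsilon)n$ for some unspecified $\varepsilon=\varepsilon(q,r,g)$. They ask for the best possible minimum degree, and in particular whether for $r=2$ it can match the known bounds for ordinary decompositions. Uniting the girth and minimum degree problems is also proposed in~\cite{DKP,P25}. For triangles this is the ``Erd\H{o}s meets Nash-Williams'' problem of Glock, K\"uhn, and Osthus~\cite{GKO}. Delcourt, Henderson, Lesgourgues, and Postle~\cite{DHLP} reduced its asymptotic form to a fractional problem, which was then solved in~\cite{DPNW}.

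Our main result is that, for every $q$ and $r$, large girth requires no extra minimum degree.

\begin{thm}[High Girth at the Decomposition Threshold]\label{thm:Main}
For all integers $q>r\ge2$ and $g$ and every real $\gamma>0$, there is $n_0$ such that every divisible $r$-graph $G$ on $n\ge n_0$ vertices with $\delta(G)\ge(\delta_q^r+\gamma)n$ has a $K_q^r$-decomposition of girth at least $g$.
\end{thm}

The constant $\delta_q^r$ is optimal by definition. Thus all the upper bounds above, and any future improvement of them, hold with arbitrarily large girth.

We obtain the same conclusion for quasirandom hosts. An $n$-vertex $r$-graph is \emph{$(c,h,p)$-typical} if any $k\le h$ distinct $(r-1)$-sets have $(1\pm c)p^kn$ common neighbors.

\begin{thm}\label{thm:Typical}
For all $q>r\ge2$ and $p\in(0,1]$, there are $c>0$ and $h$ such that for every $g$, every sufficiently large divisible $(c,h,p)$-typical $r$-graph has a $K_q^r$-decomposition of girth at least $g$.
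\end{thm}

\subsection{A Transference Theorem}

Both results are cases of one principle. An \emph{anti-edge} of an $r$-set $f$ is obtained from a copy of $K_q^r$ containing $f$ by deleting the edge $f$ (see~\cite{P25}).

\begin{definition}[Host System]
A \emph{host system} is a sequence $\mc C_1\subseteq\mc C_2\subseteq\cdots$ of classes of $r$-graphs such that the following hold for every $i$.
\begin{enumerate}
\item[(H1)] Every sufficiently large divisible member of $\mc C_i$ has a $K_q^r$-decomposition.
\item[(H2)] In every sufficiently large member of $\mc C_i$, every $r$-set of vertices has an anti-edge.
\item[(H3)] There is $\gamma_i>0$ such that if $G\in\mc C_i$ is sufficiently large, $V(G')=V(G)$, and $\Delta(G\triangle G')\le\gamma_i v(G)$, then $G'\in\mc C_{i+1}$.
\item[(H4)] Let $m$ be large in terms of $i$ and $k$, let $G\in\mc C_i$ be large in terms of $m$, and let $R$ be a set of at most $k$ vertices. Then $G[U]\in\mc C_{i+1}$ for all but an $m^{-2r}$ proportion of the $m$-sets $U\supseteq R$.
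\end{enumerate}
\end{definition}

\begin{thm}[Transference Theorem]\label{thm:Transference}
For every host system and every $g$, every sufficiently large divisible member of $\mc C_1$ has a $K_q^r$-decomposition of girth at least $g$.
\end{thm}

\subsection{High Level Proof Overview}

We follow the refined absorption scheme of Delcourt and Postle~\cite{DPI,DPII}:
\begin{enumerate}
\item[(1)] Set aside a sparse random reserve $X\subseteq G$.
\item[(2)] Build a high girth omni-absorber $A$ for $X$ inside $G$.
\item[(3)] Find a very regular family of cliques in $G\setminus(X\cup A)$.
\item[(4)] Cover $G\setminus(X\cup A)$ by a nibble that avoids short configurations, and absorb what remains of $X$.
\end{enumerate}
We use their refined omni-absorber theorem and their nibble theorem as black boxes. We do not use Theorem~\ref{thm:DP}, so we also obtain a shorter proof of it.

The difficulty is step (2). In~\cite{DPII}, each clique of the omni-absorber is replaced by a \emph{booster}, a gadget with two decompositions of large girth. These gadgets are built from Steiner systems of lower uniformity, and there is no reason for them to embed in a host near the threshold. We need three new ingredients.

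The first is a booster that is $q$-partite.

\begin{thm}[Partite Booster Theorem]\label{thm:Booster}
For all $q>r\ge2$ and $g\ge3$, some nonempty $q$-partite $r$-graph has two disjoint $K_q^r$-decompositions $\mc P$ and $\mc N$, both of girth greater than $g$, such that any $i$ members of $\mc P\cup\mc N$ with $1\le i\le g+1$ span at least $(q-r)i+r$ vertices.
\end{thm}

We derive this in a few lines from the acyclic groups that Otto~\cite{O12} constructed for finite model theory. It replaces the induction on uniformity through pairs of Steiner systems in~\cite{DPII}.

A partite booster embeds around any clique whose vertices can all be blown up. The prescribed vertices at which an absorber is attached cannot be blown up. The second ingredient is an induction on the number of such vertices, in which the missing edges are simulated by gadgets. This turns ordinary absorbers into absorbers of large girth.

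Finally, since $\delta_q^r$ is unknown, everything must be extracted from its definition. The third ingredient does this for anti-edges, ordinary absorbers, and fractional decompositions.

\subsection{Outline of Paper}

Section~\ref{s:Main} proves the main theorems assuming the results for steps (2) and (3). Section~\ref{s:Ordinary} draws consequences from (H1)--(H4), including step (3). Section~\ref{s:Boosters} proves Theorem~\ref{thm:Booster}. Section~\ref{s:Absorbers} constructs high girth absorbers, and Section~\ref{s:Omni} assembles them to complete step (2). Section~\ref{s:Conclusion} lists what remains open.

\subsection{Notation}

Fix $q>r\ge2$ and $g\ge3$, and put $s:=q-r$ and $K:=\binom qr$. A \emph{clique} is a $q$-set, which we identify with its $K$ edges. A \emph{packing} is a family of edge-disjoint cliques. A \emph{fractional decomposition} of $G$ is a nonnegative weighting of the cliques of $G$ that gives each edge total weight $1$.

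For a family $Z$ of cliques, let $V(Z)$ be its union, let $v(Z):=|V(Z)|$, and let
$$d(Z):=v(Z)-s|Z|.$$
A single clique has $d=r$, and two cliques are edge-disjoint exactly when $d>r$. A family is \emph{sparse} if $d(Z)>r$ for all subfamilies $Z$ with $2\le|Z|\le g$, that is, if its girth exceeds $g$. It is \emph{free over} a set $R$ if $|V(Z)\setminus R|\ge s|Z|$ for all subfamilies $Z$ with $|Z|\le g$. An \emph{Erd\H{o}s configuration} is a minimal packing that is not sparse. Such an $F$ has $3\le|F|\le g$ and $d(F)\le r$.

We regard $r$-graphs as integer vectors indexed by $r$-sets, extend divisibility to such vectors, and write $z\equiv z'$ if $z-z'$ is divisible. Thus $q!\,z\equiv0$ for every $z$, and an anti-edge $\bar f$ of $f$ satisfies $\bar f\equiv-f$.

Asymptotic notation refers to the order $n$ of the host. Implied constants depend only on fixed parameters, including the host system. We write $a\lesssim b$ for $a\le n^{o(1)}b$. Throughout, $x:=n^{-\varepsilon}$ for a constant $0<\varepsilon\le 1/(4K)$.

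\section{Proof of the Main Theorems}\label{s:Main}

\subsection{Two Host Systems}

We first show that anti-edges exist above the decomposition threshold.

\begin{lem}\label{lem:Cover}
Let $\gamma>0$ and let $m$ be large. If $J$ is an $r$-graph on $m$ vertices with $\delta(J)\ge(\delta_q^r+\gamma)m$, then every $r$-set $f\subseteq V(J)$ has an anti-edge in $J$.
\end{lem}
\begin{proof}
Let $t\ge m$ be a large multiple of $2(q!)^2$. Take disjoint sets $V_v$ of size $t$ for $v\in V(J)$, and a further set $W$ of size $t+r-1$. Call a set \emph{transversal} if it avoids $W$ and meets each $V_v$ at most once. The \emph{blow-up} of an $r$-set of $V(J)$ consists of the $t^r$ transversal $r$-sets lying over it. Fix an $(r-2)$-set $T\subseteq f$ and distinct vertices $w_v\in W$ for $v\notin f$.

Let $J'$ be the complete $r$-graph on $W\cup\bigcup_vV_v$ with the following disjoint families deleted:
\begin{enumerate}
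\item[(a)] the blow-ups of the non-edges of $J$ other than $f$;
\item[(b)] the non-transversal $r$-sets inside $W\cup\bigcup_{u\in f}V_u$;
\item[(c)] for each $v\notin f$, the $r$-sets with two vertices in $V_v\cup\{w_v\}$ and one in $V_u$ for each $u\in T$.
\end{enumerate}
A complete $r$-graph whose order is $r-1$ modulo $t$ is divisible, and so is every blow-up. Hence (a) and (b) are divisible. In (c), every set of size less than $r$ has degree divisible by $t/2$. So $J'$ is divisible.

An $(r-1)$-set loses at most $(m-\delta(J))t$ edges in (a), at most $(r+2)t$ in (b), and at most $t$ in (c). Therefore
$$\delta(J')\ge(\delta(J)-r-2)t\ge(\delta_q^r+\gamma/2)v(J'),$$
and $J'$ has a decomposition. In particular, an edge in the blow-up of $f$ lies in a clique of $J'$. This clique is transversal by (b) and (c). By (a), its projection gives an anti-edge of $f$ in $J$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:Main} and~\ref{thm:Typical} assuming Theorem~\ref{thm:Transference}]
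For Theorem~\ref{thm:Main}, let $\mc C_i$ consist of the $r$-graphs $G$ with $\delta(G)\ge(\delta_q^r+\gamma/i)v(G)$. Then (H1) holds by definition, (H2) is Lemma~\ref{lem:Cover}, and (H3) is clear. For (H4), Hoeffding's inequality shows that each of the at most $m^{r-1}$ degree conditions in a random $U$ fails with probability $e^{-\Omega(m)}$.

For Theorem~\ref{thm:Typical}, by~\cite{K14} or~\cite[Theorem 1.1]{GKLO16} there are $c_0\in(0,1)$ and $h\ge K$ such that all large divisible $(c_0,h,p)$-typical $r$-graphs have decompositions. Let $\mc C_i$ consist of the $((1-2^{-i})c_0,h,p)$-typical $r$-graphs. Anti-edges can be found one vertex at a time, and (H3) and (H4) follow as before. Take $c:=c_0/2$.
\end{proof}

For the rest of the paper we fix a host system.

\subsection{Reserves and Regularity Boosting}

The next lemma handles step (1).

\begin{lem}\label{lem:Reserve}
Let $G\in\mc C_i$ for a fixed $i$, or let $G=K_n^r$. Then every $r$-set has $\Omega(n^s)$ anti-edges in $G$. Moreover, there is $X\subseteq G$ with $\Delta(X)\le2xn$ in which every $r$-set has at least $x^Kn^s$ anti-edges.
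\end{lem}
\begin{proof}
The first claim is clear for $K_n^r$. For $G\in\mc C_i$, fix a large $m$. By (H4) and (H2), at least half of the $m$-sets containing a given $r$-set contain one of its anti-edges. Each anti-edge lies in $\binom{n-q}{m-q}$ such sets, so the claim follows.

Now keep each edge independently with probability $x$. The degree bound follows from Chernoff's inequality. The expected number of surviving anti-edges of an $r$-set $f$ is $\Omega(x^{K-1}n^s)$. For $j\ge1$, there are $O(n^j)$ edges with $j$ vertices outside $f$, and each affects this number by $O(n^{s-j})$. By McDiarmid's inequality, the number is below $x^Kn^s$ with probability $\exp(-\Omega(x^{2K}n))$. A union bound finishes the proof.
\end{proof}

For step (3) we use the following lemma, which is proved in Section~\ref{s:Ordinary}.

\begin{lem}\label{lem:Boost}
There is a constant $c>0$ for which the following holds. Let $G\in\mc C_1$ and $G'\subseteq G$ with $\Delta(G\setminus G')=o(n)$. Let $\mc B$ be a family of cliques with each $r$-set in $o(n^s)$ members. Then there is a family of cliques of $G'$, disjoint from $\mc B$, with each edge of $G'$ in $(1\pm n^{-1/3})cn^s$ members.
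\end{lem}

\subsection{Forbidden Submatchings with Reserves}

For step (4) we use the following case of a theorem from~\cite{DP22}, which is also stated in~\cite[Section 2.2]{DPII}.

\begin{thm}[Delcourt and Postle]\label{thm:Nibble}
For all integers $K,g\ge2$ and real $\beta\in(0,1)$, there is $\alpha>0$ such that the following holds for large $D$. Let $\mc G_1$ be a $K$-uniform hypergraph on a set $V_1$. Let $\mc G_2$ be a $K$-uniform hypergraph on a disjoint union $V_1\cup V_2$, each of whose edges has exactly one vertex in $V_1$. Let some matchings of $\mc G_1\cup\mc G_2$, of sizes between $2$ and $g$, be called conflicts. Suppose that:
\begin{enumerate}
\item[(i)] all degrees in $\mc G_1$ lie in $[D-D^{1-\beta},D]$, and all codegrees in $\mc G_1\cup\mc G_2$ are at most $D^{1-\beta}$;
\item[(ii)] in $\mc G_2$, vertices of $V_1$ have degree at least $D^{1-\alpha}$ and vertices of $V_2$ have degree at most $D$;
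\item[(iii)] each edge lies in at most $\alpha D^{k-1}\log D$ conflicts of size $k$, and any $t$ edges with $2\le t<k$ lie in at most $D^{k-t-\beta}$;
\item[(iv)] for each edge $Q$ and vertex $e\notin Q$, at most $D^{1-\beta}$ conflicts $\{Q,Q'\}$ have $e\in Q'$;
\item[(v)] for disjoint edges $Q_1,Q_2$, at most $D^{1-\beta}$ edges $Q$ make both $\{Q_1,Q\}$ and $\{Q_2,Q\}$ conflicts.
\end{enumerate}
Then $\mc G_1\cup\mc G_2$ has a matching that covers $V_1$ and contains no conflict.
\end{thm}

\subsection{High Girth Omni-Absorbers}

Here is the result for step (2), which is proved in Section~\ref{s:Omni}.

\begin{thm}[High Girth Omni-Absorber Theorem]\label{thm:Omni}
Let $G\in\mc C_1$ and $X\subseteq G$ with $\Delta(X)\le2xn$. For each $r$-set $e$, let $\mc K_e$ be a family of cliques containing $e$. Then there are
\begin{itemize}
\item an $r$-graph $A\subseteq G\setminus X$ with $\Delta(A)\lesssim xn$ and $X\cup A$ divisible,
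\item a family of \emph{blocked} cliques, and
\item a family of \emph{conflicts}, each a packing of between $2$ and $g$ unblocked cliques,
\end{itemize}
such that the following hold.
\begin{enumerate}
\item[(A1)] Let $\mc M$ be a packing in $G\setminus A$ containing no blocked clique and no conflict, and suppose that the set $Y$ of edges of $X$ covered by $\mc M$ is divisible. Then $A\cup(X\setminus Y)$ has a decomposition whose union with $\mc M$ is sparse.
\item[(A2)] Each $r$-set $e$ lies in $\lesssim xn^s$ blocked cliques, of which $\lesssim x|\mc K_e|+n^{s-1}$ belong to $\mc K_e$.
\item[(A3)] Each clique lies in $O(n^{s(k-1)})$ conflicts of size $k$, and any $t$ cliques with $2\le t<k$ lie in $\lesssim n^{s(k-t)-1}$.
\item[(A4)] For each clique $Q$ and $r$-set $e\not\subseteq Q$, there are $\lesssim n^{s-1}$ conflicts $\{Q,Q'\}$ with $e\subseteq Q'$.
\item[(A5)] For edge-disjoint cliques $Q_1,Q_2$, there are $\lesssim n^{s-1}$ cliques $Q$ that make both $\{Q_1,Q\}$ and $\{Q_2,Q\}$ conflicts.
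\end{enumerate}
\end{thm}

\subsection{Proof of the Transference Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:Transference}]
Let $\beta:=1/(4s)$, take $\alpha$ from Theorem~\ref{thm:Nibble}, and put $\varepsilon:=\min\{\alpha,1\}/(4K)$. Let $G\in\mc C_1$ be large and divisible, and take $X$ from Lemma~\ref{lem:Reserve}. Let $\mc K_e$ consist of the cliques formed by $e$ and one of its anti-edges in $X$. Apply Theorem~\ref{thm:Omni} and put $G':=G\setminus(X\cup A)$. Note that $G'$ is divisible.

We apply Theorem~\ref{thm:Nibble} with $V_1:=G'$ and $V_2:=X$, viewing cliques as sets of edges. Let $\mc G_1$ be given by Lemma~\ref{lem:Boost}, with $\mc B$ the family of blocked cliques, and let $D:=(1+n^{-1/3})cn^s$. Let $\mc G_2$ consist of the unblocked members of $\mc K_e$ for $e\in G'$. We keep the conflicts contained in $\mc G_1\cup\mc G_2$.

We have $D^{-\beta}=\Theta(n^{-1/4})$, and two edges lie in $O(n^{s-1})$ cliques. This gives (i). By (A2), each $e\in G'$ has degree at least $x^Kn^s/2\ge D^{1-\alpha}$ in $\mc G_2$. Each member of $\mc G_2$ has $K-1\ge2$ edges in $X$, so each edge of $X$ has degree $O(xn^s)$. This gives (ii). Conditions (iii)--(v) follow from (A3)--(A5).

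We obtain a packing $\mc M$, with no blocked clique and no conflict, that decomposes $G'\cup Y$ for some $Y\subseteq X$. Since $G'$ is divisible, so is $Y$. By (A1), $\mc M$ extends to a sparse decomposition of $G$.
\end{proof}

\section{Consequences of an Ordinary Decomposition Theorem}\label{s:Ordinary}

\subsection{Random Extensions}

A multiset of vertex sets of bounded size, called \emph{roots}, is \emph{thin} if every $j$-set with $0\le j<r$ lies in $\lesssim xn^{r-j}$ roots and every $r$-set lies in $\lesssim1$ roots. For example, the edges of an $r$-graph with $\Delta\lesssim xn$ form a thin family.

Suppose that each root $R$ of a thin family has a set of $\Omega(n^b)$ \emph{extensions}. Each is a sequence of $b=b(R)=O(1)$ distinct vertices outside $R$. Choose extensions $\phi_R$ uniformly and independently, and let $R^+$ consist of $R$ and the vertices of $\phi_R$. Two roots $R,R'$ \emph{collide} if $R^+\cap R'^+$ contains an $r$-set that is not contained in $R\cap R'$. A \emph{selection} $\sigma$ prescribes the extensions of some roots. We write $\mathbb P(\sigma)$ for the probability that it occurs under these independent choices.

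\begin{lem}\label{lem:Random}
Call collisions bad. Suppose further bad events are given, each depending on $O(1)$ roots, such that those depending on any one root have total probability $o(1)$. Then with positive probability no bad event occurs. Conditional on this, the following hold.
\begin{enumerate}
\item[(a)] A selection $\sigma$ on $k$ roots occurs with probability at most $2^k\,\mathbb P(\sigma)$.
\item[(b)] Let $\mc T$ be a multiset of selections, each on $O(1)$ roots. Suppose that for every selection $\sigma$, including the empty one,
$$\mu(\sigma):=\sum_{\tau\in\mc T:\ \tau\supseteq\sigma}\mathbb P(\tau\setminus\sigma)\lesssim M.$$
Then with probability $1-n^{-\omega(1)}$, the number of members of $\mc T$ that occur is $\lesssim M$.
\item[(c)] With probability $1-n^{-\omega(1)}$, every $(r-1)$-set lies in $\lesssim xn$ of the sets $R^+$.
\end{enumerate}
\end{lem}
\begin{proof}
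Let $S$ be a $j$-set with $j\le r$. Summing over the possibilities for $S\cap R$ gives
\begin{equation}\label{eq:Load}
\sum_{R\not\supseteq S}\mathbb P(S\subseteq R^+)\lesssim\sum_{i<j}xn^{r-i}\cdot n^{-(j-i)}\lesssim xn^{r-j}.
\end{equation}
Similarly, suppose that $R$ and $R'$ collide on an $r$-set with $i<r$ vertices in $R\cap R'$. Given $R$, there are $\lesssim xn^{r-i}$ choices for $R'$. For each, the other $r-i$ vertices coincide with probability $O(n^{-(r-i)})$. So the collisions at $R$ have total probability $\lesssim x$.

Apply the Lov\'asz Local Lemma, giving each bad event twice its probability as its weight. This proves the first assertion, and the standard bound on the conditional distribution~\cite{HSS} proves (a).

For (b) we use the moment method as in~\cite{JOR}. Fix $k$ and sum over mutually consistent $\tau_1,\dots,\tau_k\in\mc T$ in order. Each $\tau_i$ meets the union of its predecessors in one of $O_k(1)$ selections. By (a), the $k$-th moment of the count is therefore $\lesssim M^k$. Now apply Markov's inequality and let $k$ grow slowly. Finally, (c) follows from (b), thinness, and~\eqref{eq:Load}.
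\end{proof}

\subsection{Divisible Subgraphs and Ordinary Absorbers}

\begin{lem}\label{lem:Divisible}
Let $J\in\mc C_i$ have $n$ vertices, where $i$ is fixed, and let $w$ be a nonnegative weighting of its edges. Then there is $J_0\subseteq J$ such that $J\setminus J_0$ is divisible, $\Delta(J_0)=o(n)$, and $w(J_0)\le o(1)\cdot w(J)$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:Reserve}, there is $B\subseteq K_n^r$ with $\Delta(B)\le2xn$ that contains an anti-edge of every $r$-set. Hence $J\equiv-\sum_{f\in B}c_ff$ for some integers $0\le c_f<q!$.

Apply Lemma~\ref{lem:Random} with $c_f$ copies of each $f\in B$ as roots, and with their anti-edges in $J$ as extensions. Since there are no collisions, the chosen anti-edges are edge-disjoint. Their union $J_0$ therefore satisfies $J_0\equiv J$. By (c), $\Delta(J_0)\lesssim xn$ with high probability. By (a) and~\eqref{eq:Load}, each edge lies in $J_0$ with probability $\lesssim x$. Markov's inequality now bounds $w(J_0)$.
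\end{proof}

Let $L$ be an $r$-graph on a set $R$. An \emph{absorber} for $L$ on $R$ is an $r$-graph $A$ with no edge inside $R$, together with a decomposition of $A\cup L$ (the \emph{on side}) and a decomposition of $A$ (the \emph{off side}).

\begin{lem}\label{lem:OrdinaryAbsorber}
For every $k$ there is $m$ such that the following holds for large $G\in\mc C_1$. If $|R|\le k$ and $L\subseteq G[R]$ is divisible, then for at least half of the $m$-sets $U\supseteq R$, the $r$-graph $G[U]$ contains an absorber for $L$ on $R$.
\end{lem}
\begin{proof}
Take $m$ large. By (H4) it suffices to consider $U$ with $G[U]\in\mc C_2$. Deleting the edges inside $R$ leaves a member of $\mc C_3$. By Lemma~\ref{lem:Divisible} and (H3), this has a divisible spanning subgraph $A\in\mc C_4$. Then $A\cup L\in\mc C_5$ is also divisible, and both have decompositions by (H1).
\end{proof}

\subsection{Fractional Decompositions}

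\begin{lem}\label{lem:Fractional}
For each $i$, every large $J\in\mc C_i$ has a fractional decomposition.
\end{lem}
\begin{proof}
Suppose not. By Farkas' Lemma, there is $y:J\to\mathbb R$ with $y(J)<0$ and $y(Q)\ge0$ for every clique $Q$ of $J$. Let $P$ be the set of edges with $y>0$, and put $a:=y(P)$ and $b:=-y(J\setminus P)$. Then $0\le a<b$.

Let $k:=\lceil2/\gamma_i\rceil$. A random partition splits $P$ into $k$ parts, each with $\Delta\le\gamma_in$. Deleting the part of largest weight from $J$ leaves $J'\in\mc C_{i+1}$ with
$$y(J')\le(1-1/k)a-b<-b/k.$$
Apply Lemma~\ref{lem:Divisible} to $J'$ with the weighting $|y|$, whose total is less than $2b$. We obtain a divisible $J''\subseteq J'$ in $\mc C_{i+2}$ with $y(J'')<0$. But $J''$ has a decomposition by (H1), so $y(J'')\ge0$, a contradiction.
\end{proof}

We spread out the weights by averaging over small vertex sets. This argument is due to Delcourt, Lesgourgues, and Postle~\cite{DLP}; see also~\cite{DHLP} and Lang~\cite{L23}.

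\begin{proof}[Proof of Lemma~\ref{lem:Boost}]
Fix a large $m$. Call an $m$-set $U$ \emph{good} if $G[U]\in\mc C_2$ and $U$ contains no edge of $G\setminus G'$ and no member of $\mc B$. For $e\in G'$, let $\theta(e)$ be the proportion of good sets among the $m$-sets containing $e$. Then $\theta(e)\ge1-m^{-2r}-o(1)$, so
$$w(e):=(1-m^{-r})/\theta(e)\in[1-m^{-r},1].$$
For good $U$, the restriction of $w$ to $G[U]$ is a convex combination of $G[U]$ and the $r$-graphs $G[U]\setminus\{f\}$, where the latter has coefficient $1-w(f)$. These all lie in $\mc C_3$. By Lemma~\ref{lem:Fractional}, the restriction is therefore a nonnegative combination of cliques of $G[U]$.

Sum these combinations over all good $U$ and divide by $(1-m^{-r})\binom{n-r}{m-r}$. The result is a fractional decomposition of $G'$ that avoids $\mc B$ and has all weights at most $1/(cn^s)$, for some constant $c>0$. Keep each clique independently with probability $cn^s$ times its weight, and apply Chernoff's inequality.
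\end{proof}

\section{High Girth Partite Boosters}\label{s:Boosters}

\subsection{Acyclic Groups}

Let $E$ be a finite set. An \emph{$E$-group} is a finite group $\Gamma$ generated by involutions $\sigma_e$ for $e\in E$, with a homomorphism to $\mathbb Z_2^E$ that sends the generators to the standard basis. In particular, every element is even or odd. For $S\subseteq E$, let $\Gamma_S:=\langle\sigma_e:e\in S\rangle$.

A \emph{coset cycle} of length $\ell\ge2$ is a cyclic sequence $(a_t,S_t)_{t\in\mathbb Z_\ell}$, with $a_t\in\Gamma$ and $S_t\subseteq E$, such that for all $t$,
$$a_{t+1}\in a_t\Gamma_{S_t}\qquad\text{and}\qquad a_t\Gamma_{S_{t-1}\cap S_t}\cap a_{t+1}\Gamma_{S_t\cap S_{t+1}}=\emptyset.$$
Its \emph{rank} is $\max_t|S_t|$. There is no coset cycle of length two on the sets $S,T$ exactly when
\begin{equation}\label{eq:Intersection}
\Gamma_S\cap\Gamma_T=\Gamma_{S\cap T}.
\end{equation}

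\begin{thm}[Otto~\cite{O12}]\label{thm:Otto}
For all $E$ and $N\ge2$, there is an $E$-group with no coset cycle of length at most $N$.
\end{thm}

Closely related groups were constructed by Januszkiewicz and \'Swi\k{a}tkowski~\cite{JS}. Since the theorem may be unfamiliar in design theory, we recall Otto's argument.

\begin{proof}
A \emph{$k$-chain} of an $E$-group $\Gamma$ is built as follows. Take sets $S_1,\dots,S_\ell\subseteq E$ of size at most $k$, with $\ell\le N$, and disjoint copies $C_t$ of left cosets of $\Gamma_{S_t}$. For each $t<\ell$, identify a left coset of $\Gamma_{S_t\cap S_{t+1}}$ in $C_t$ with one in $C_{t+1}$, respecting right multiplication. We require the two cosets used in any one $C_t$ to be disjoint. Each $\sigma_e$ acts on the chain: it multiplies on the right in every $C_t$ with $e\in S_t$, and fixes all other points.

Let $\Gamma^0:=\mathbb Z_2^E$. Let $\Gamma^{k+1}$ be the permutation group generated by the $\sigma_e$ acting on the disjoint union of $\Gamma^k$ and all its $k$-chains. It is an $E$-group that maps onto $\Gamma^k$. We prove by induction on $k$ that:
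\begin{enumerate}
\item[(a)] the map $\Gamma^{k+1}_T\to\Gamma^k_T$ is an isomorphism whenever $|T|\le k$;
\item[(b)] $\Gamma^{k+1}$ has no coset cycle of length at most $N$ and rank at most $k$.
\end{enumerate}
The theorem is the case $k=|E|$ of (b).

First we deduce (b) from (a). By (a), $\Gamma^{k+1}$ has the same $k$-chains as $\Gamma^k$, so it acts on its own $k$-chains. Given a coset cycle as in (b), take copies $C_t$ of $a_t\Gamma_{S_t}$ for $1\le t\le\ell$. For $t<\ell$, glue $C_t$ to $C_{t+1}$ along $a_{t+1}\Gamma_{S_t\cap S_{t+1}}$. This is a $k$-chain, and the point $a_1$ of $C_1$ lies in no other $C_t$. But the product $\prod_{t=1}^{\ell}a_t^{-1}a_{t+1}=1$ moves this point into $C_\ell$, a contradiction.

Statement (a) is trivial for $k=0$, so let $k\ge1$ and write $\Gamma:=\Gamma^k$. We must show that every relation among the generators of $\Gamma_T$ holds on each of their orbits $O$ in a $k$-chain of $\Gamma$.

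By (b) for $k-1$, equation~\eqref{eq:Intersection} holds for any two subsets of one $S_t$. (It is trivial if either subset is $S_t$ itself.) Hence a coset of $\Gamma_{T\cap S_t}$ in $C_t$ meets $C_{t\pm1}$ in at most one coset of $\Gamma_{T\cap S_t\cap S_{t\pm1}}$. It follows that $O$ is itself a chain, with sets $T\cap S_t$ for $t$ in an interval. If one of these sets is $T$, then $O$ is a single coset of $\Gamma_T$ and the relation holds. Otherwise $O$ is a $(k-1)$-chain of $\Gamma$. By (a) for $k-1$, the group $\Gamma$ acts on such chains, so again the relation holds.
\end{proof}

\subsection{The Construction}

\begin{proof}[Proof of Theorem~\ref{thm:Booster}]
Apply Theorem~\ref{thm:Otto} with $E:=\binom{[q]}r$ and $N:=(g+1)K$. For $a\in\Gamma$ and $I\in E$, let $c_I(a):=a\Gamma_{E\setminus\{I\}}$. By~\eqref{eq:Intersection}, distinct elements $a,a'$ differ in some $c_I$. If they differ only in $c_I$, then $a'=a\sigma_I$.

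We claim that every nonempty $Z\subseteq\Gamma$ with $|Z|\le g+1$ has an element $a$ with $c_I(a)\cap Z=\{a\}$ for some $I$. Consider the graph on the cosets $c_I(a)$ with $a\in Z$ and $I\in E$, in which intersecting cosets are adjacent. It has at most $N$ vertices. An induced cycle $u_1,\dots,u_\ell$ with $\ell\ge4$ would give a coset cycle, by choosing $a_t\in u_{t-1}\cap u_t$. So the graph is chordal, and it has a vertex $c_I(a)$ whose neighbors are pairwise adjacent. Suppose that this coset contains another $a'\in Z$. Choose $I'$ with $c_{I'}(a)\ne c_{I'}(a')$. These two cosets are disjoint and both are neighbors of $c_I(a)$, a contradiction. This proves the claim.

To each $a\in\Gamma$ assign the clique
$$Q(a):=\big\{\big(i,(c_I(a))_{I\not\ni i}\big):i\in[q]\big\},$$
which has one vertex in each of $q$ classes. Let $\mc P$ consist of the cliques of even elements, and let $\mc N$ consist of those of odd elements. The cliques $Q(a)$ and $Q(a\sigma_I)$ agree in all classes $i\in I$. Hence $\mc P$ and $\mc N$ cover the same edges.

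If $c_I(a)\ne c_I(a')$, then $Q(a)$ and $Q(a')$ differ in all $s$ classes outside $I$. So distinct elements give distinct cliques. By the claim, among at most $g+1$ of these cliques, one has $s$ vertices lying in none of the others. Removing it does not increase $d$. Repeating this until one clique remains shows that $d\ge r$.

If the cliques all have the same parity, stop instead when two remain. The corresponding elements differ in two cosets $c_I,c_{I'}$, so the two cliques share at most $|I\cap I'|<r$ vertices. Hence $d>r$. Thus $\mc P$ and $\mc N$ are sparse, and in particular they are packings.
\end{proof}

\section{High Girth Absorbers}\label{s:Absorbers}

An absorber on $R$ is \emph{strong} if both its sides are sparse and free over $R$. This corresponds to large rooted girth in~\cite{DPII}. In this section we prove the following.

\begin{thm}\label{thm:Absorber}
Let $G\in\mc C_1$, let $R_0\subseteq V(G)$ have bounded size, and let $L_0\subseteq G[R_0]$ be divisible. Then there is a strong absorber for $L_0$ on $R_0$ that has $b=O(1)$ vertices outside $R_0$ and $\Omega(n^b)$ embeddings into $G$ fixing $R_0$.
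\end{thm}

\subsection{Gluing Sparse Families}

\begin{lem}\label{lem:Glue}
Let $U,W_1,\dots,W_k$ be disjoint sets, and let $R_1,\dots,R_k\subseteq U$. Let $\mc Z_0$ be a sparse family on $U$ whose members meet each $R_i$ in at most $r$ vertices. For $i\ge1$, let $\mc Z_i$ be a sparse family on $R_i\cup W_i$ that is free over $R_i$. If $\bigcup_{i\ge0}\mc Z_i$ is a packing, then it is sparse. It is also free over every $R\subseteq U$ over which $\mc Z_0$ is free.
\end{lem}
\begin{proof}
The last statement is immediate. For the first, let $Z=\bigcup Z_i$ with $Z_i\subseteq\mc Z_i$ and $2\le|Z|\le g$. Deleting a whole part $Z_i$ with $i\ge1$ does not increase $d$. So we may assume that $Z$ lies in one family, or that $|Z|=2$, or that $Z=\{Q\}\cup Z_i$ with $Q\in\mc Z_0$ and $|Z_i|\ge2$. In the first two cases, $d(Z)>r$ by hypothesis. In the third, $Q$ has at least $s$ vertices outside $V(Z_i)$, so $d(Z)\ge d(Z_i)>r$.
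\end{proof}

\subsection{Abundant Patterns}

Call the vertices of $R_0$ \emph{pinned}. A \emph{pattern} is an $r$-graph $J$ of bounded order with $R_0\subseteq V(J)$. It is \emph{abundant} if it has $\Omega(n^{v(J)-|R_0|})$ embeddings into $G$ fixing $R_0$. The pattern $L_0$ is abundant. Deleting edges, and adding or deleting unpinned isolated vertices, preserves abundance. So do the following operations.
\begin{enumerate}
\item[(O1)] \emph{Add a twin of an unpinned vertex.} This follows from the Cauchy--Schwarz inequality, since the non-injective maps are negligible.
\item[(O2)] \emph{Attach an anti-edge to any $r$-set, using new vertices.} This follows from Lemma~\ref{lem:Reserve}.
\item[(O3)] \emph{Given $R\subseteq V(J)$ and a divisible $L\subseteq J[R]$, attach a suitable absorber for $L$ on $R$, using new vertices.} Here we apply Lemma~\ref{lem:OrdinaryAbsorber} to each embedding of $J$, and choose the most frequent of the boundedly many labelled absorbers that arise.
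\end{enumerate}
We use a bounded number of operations, each of bounded size. Hence the implied constants are uniform over $R_0$ and $L_0$.

\begin{proof}[Proof of Theorem~\ref{thm:Absorber}]
We prove the following statement by induction on $j$.
\begin{quote}
If $J$ is abundant, $R\subseteq V(J)$ has at most $j$ pinned vertices, and $L\subseteq J[R]$ is divisible, then a strong absorber for $L$ on $R$ can be attached to $J$, using new vertices, so that the result is abundant.
\end{quote}
The theorem is the case $J=L=L_0$ and $R=R_0$.

\medskip\noindent\emph{Case 1: $L$ is a clique $Q$ and $R$ is its vertex set.} Take the booster $(\mc P,\mc N)$ of Theorem~\ref{thm:Booster}, and identify one member of $\mc N$ with $Q$. Each other vertex of the booster lies in the class of a unique vertex $u\in Q$. If $u$ is unpinned, add this vertex to $J$ as a twin of $u$. If $u$ is pinned, add it as an isolated vertex and call it a \emph{ghost}. Call an edge or clique of the booster \emph{virtual} if it contains a ghost, and \emph{real} otherwise. All real edges are now in the pattern.

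We replace each virtual edge $f$ by a fake edge, in the spirit of~\cite{DPI}. Extend $f$ to a $q$-set using new isolated vertices, and attach an anti-edge to each $r$-subset of this set other than $f$. The union $f^*$ of these anti-edges satisfies $f^*\equiv f$.

For each virtual clique $Q'$, let $L(Q')$ be obtained by replacing every virtual edge $f$ of $Q'$ by $f^*$. This is a divisible subgraph of the pattern. Let $R(Q')$ consist of $Q'$ and the vertices of these fake edges. Since $Q'$ contains a ghost, it misses a pinned vertex of $Q$. So $R(Q')$ has fewer than $j$ pinned vertices, and by induction we may attach a strong absorber for $L(Q')$ on $R(Q')$. When $j=0$ there are no virtual cliques, so no induction hypothesis is needed.

We now define the absorber for $Q$. Its on side consists of
\begin{itemize}
\item the real cliques of $\mc P$,
\item the on sides of the absorbers for the virtual cliques of $\mc P$, and
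\item the off sides of the absorbers for the virtual cliques of $\mc N$.
\end{itemize}
This family decomposes the union of the real edges, the fake edges, and the attached absorbers. The off side is defined by exchanging $\mc P$ and $\mc N$ and omitting $Q$. It decomposes the same $r$-graph without the edges of $Q$.

By Theorem~\ref{thm:Booster}, any two cliques of the booster share at most $r$ vertices. Hence each real clique meets each $R(Q')$ in at most $r$ vertices. Also $d(Z\cup\{Q\})\ge r$ for any family $Z$ of at most $g$ other cliques of the booster, which says that these cliques are free over $Q$. Apply Lemma~\ref{lem:Glue} to each side, with $U$ the vertex set of the booster and its fake edges. It shows that the absorber is strong.

\medskip\noindent\emph{Case 2: $L$ is arbitrary.} Use (O3) to attach an absorber for $L$ on $R$, with on side $\mc P_0$ and off side $\mc N_0$. Each of its cliques has at most $j$ pinned vertices. By Case 1, we may attach a separate strong absorber to each member of $\mc P_0$ and to each member of $\mc N_0$.

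As the new on side, take the on sides for the members of $\mc P_0$ and the off sides for the members of $\mc N_0$. As the new off side, make the opposite choices. This is an absorber for $L$ on $R$. It is strong by Lemma~\ref{lem:Glue} with $\mc Z_0=\emptyset$.
\end{proof}

\section{Proof of the High Girth Omni-Absorber Theorem}\label{s:Omni}

Let $G$, $X$, and the families $\mc K_e$ be as in Theorem~\ref{thm:Omni}.

\subsection{Moving a Template into the Host}

We start from the Refined Omni-Absorber Theorem.

\begin{thm}[Delcourt and Postle~\cite{DPI}]\label{thm:Refined}
There is $C=C(q,r)$ such that the following holds for large $n$. If $X\subseteq K_n^r$ and $\Delta(X)\le n/C$, then there are $A_0\subseteq K_n^r\setminus X$ and a family $\mc H$ of cliques of $X\cup A_0$ such that:
\begin{enumerate}
\item[(a)] $\Delta(A_0)\le C\max\{\Delta(X),n^{1-1/r}\log n\}$;
\item[(b)] each edge lies in at most $C$ members of $\mc H$;
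\item[(c)] for each divisible $Y\subseteq X$, some subfamily $\mc H(Y)$ decomposes $Y\cup A_0$.
\end{enumerate}
\end{thm}

Take such $A_0$ and $\mc H$. Both $X\cup A_0$ and $\mc H$ are thin. The template $A_0$ need not lie in $G$. As in~\cite{DHLP,HP}, we move it into $G$ using gadgets, here the anti-cliques described in~\cite{P25}.

Apply Lemma~\ref{lem:Random} with the edges of $X\cup A_0$ as roots and their anti-edges in $G$ as extensions. We obtain edge-disjoint anti-edges $\bar e\subseteq G\setminus X$ for $e\in X\cup A_0$. Let $\bar A$ be their union. The \emph{pieces} are the $r$-graphs
$$\bigcup_{e\in H}\bar e\quad(H\in\mc H)\qquad\text{and}\qquad\{e\}\cup\bar e\quad(e\in X).$$
Each piece is a divisible subgraph of $G$. By Theorem~\ref{thm:Refined}(c), for every divisible $Y\subseteq X$,
\begin{equation}\label{eq:Pieces}
\text{the pieces indexed by $\mc H(Y)$ and by $X\setminus Y$ partition $\bar A\cup(X\setminus Y)$.}
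\end{equation}
In particular, $X\cup\bar A$ is divisible and each of its edges lies in a piece.

With high probability, the vertex sets of the pieces form a thin family. Indeed, fix a $j$-set $S$ with $j\le r$. The pieces whose index $H$ or $e$ already contains $S$ are few enough, since $\mc H$ and $X$ are thin. The expected number of other pieces containing $S$ is $\lesssim xn^{r-j}$, by the calculation in~\eqref{eq:Load}. Each anti-edge lies in $O(1)$ pieces, so Lemma~\ref{lem:Random}(b) applies with $M=xn^{r-j}+1$.

Fix such an outcome. From now on, the \emph{roots} are the vertex sets of the pieces. For each piece, take a strong absorber from Theorem~\ref{thm:Absorber}, and let the extensions of its root be the embeddings of that absorber into $G$.

Call a clique \emph{clean} if it meets every root in at most $r$ vertices. Then
\begin{equation}\label{eq:Clean}
\text{each $r$-set $e$ lies in $\lesssim n^{s-1}$ cliques that are not clean.}
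\end{equation}
Indeed, one of the $r+1$ vertices shared with a root lies outside $e$, and it has $\lesssim1$ choices given the other $r$.

\subsection{Counting Configurations}

An extension \emph{hosts} a family of cliques if the family lies in one side of the embedded absorber. Let $Z$ be a nonempty family of cliques. A \emph{$u$-completion} of $Z$ consists of
\begin{itemize}
\item an Erd\H{o}s configuration $F\supsetneq Z$,
\item a partition of $F\setminus Z$ into $u$ \emph{loose} cliques and some nonempty \emph{parts}, and
\item a selection on distinct roots, one for each part, whose extensions host the parts.
\end{itemize}
Its \emph{weight} is the probability of this selection, and it \emph{occurs} if the selection does. The following estimates adapt those in~\cite[Sections 5 and 6]{DPII}.

\begin{lem}\label{lem:Count}
The $u$-completions of $Z$ have total weight $\lesssim n^{su}$. Moreover:
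\begin{enumerate}
\item[(a)] If $|Z|\ge2$, their total weight is $\lesssim n^{su-1}$.
\item[(b)] If $Z=\{Q\}$ and $v\notin Q$, those with $v\in V(F)$ have weight $\lesssim n^{su-1}$.
\item[(c)] If $Z=\{Q\}$ with $Q$ clean, those with at least one part have weight $\lesssim xn^{su}$.
\item[(d)] If $Z=\{Q\}$ with $Q$ clean and $v\notin Q$, those using a root $R$ with $v\in R^+$ have weight $\lesssim n^{su-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
The \emph{trace} of a part $P$ hosted at $R$ is $\rho:=V(P)\cap R$. There are $O(1)$ isomorphism types for $F$ together with $Z$, the partition, and the traces. Fix one. There are then $O(n^{v(F)-v(Z)})$ choices of $F$, where
$$v(F)-v(Z)\le s|F\setminus Z|+r-d(Z).$$
Given $F$, consider a part $P$ with trace $\rho$. A root containing $\rho$ hosts $P$ with this trace with probability $O(n^{|\rho|-v(P)})$. Summing over roots, $P$ contributes a factor
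\begin{equation}\label{eq:Part}
\lesssim xn^{r-v(P)}\quad\text{if }|\rho|<r,\qquad\qquad\lesssim n^{|\rho|-v(P)}\quad\text{if }|\rho|\ge r.
\end{equation}
Since the absorbers are strong, $v(P)\ge s|P|+\max\{r,|\rho|\}$. So each factor is $\lesssim n^{-s|P|}$, and the total weight is $\lesssim n^{su+r-d(Z)}$. As $Z$ is a proper subfamily of $F$, we have $d(Z)\ge r$, with strict inequality if $|Z|\ge2$. This proves the first assertion and (a). In (b), one more vertex of $F$ is prescribed, which saves a factor $n$.

For (c), take any part $P$. For (d), we may assume by (b) that $v\notin V(F)$, and we take the part $P$ hosted at $R$. If $v\in R^+\setminus R$, then one more vertex of the extension is prescribed, which saves a factor $n$. So in (d) we assume that $v\in R$. There are three cases.

Suppose first that $|\rho|<r$. Then~\eqref{eq:Part} has the factor $x$ needed in (c). In (d), only $\lesssim n^{r-|\rho|-1}$ roots contain $\rho\cup\{v\}$, so $P$ contributes $\lesssim n^{-s|P|-1}$.

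Suppose next that $|\rho|\ge r$ and $\rho\subseteq Q$. Since $Q$ is clean, $|\rho|=r$. Since $F$ is a packing, $|P|\ge2$. So $v(P)>s|P|+r$, and again $P$ contributes $\lesssim n^{-s|P|-1}$.

Finally, suppose that $|\rho|\ge r$ and that there is $w\in\rho\setminus Q$. When choosing $F$, choose $w$ last. It lies in a root with $r-1$ vertices already chosen, so it has $\lesssim xn$ choices. In (d) this root also contains $v$, so $w$ has $\lesssim1$ choices.
\end{proof}

\subsection{Choosing the Absorbers}

\begin{proof}[Proof of Theorem~\ref{thm:Omni}]
We apply Lemma~\ref{lem:Random} with one further bad event for each set of between $2$ and $g$ roots. The event is that some Erd\H{o}s configuration splits into nonempty parts, one hosted at each of these roots.

To check the hypothesis, fix a root $R$ and expose its extension. There are $O(1)$ choices for the part $Z$ that it hosts, and the other parts form a $0$-completion of $Z$. By Lemma~\ref{lem:Count}, these completions have weight $\lesssim x$, unless $Z$ is a single clique that is not clean. In that case they have weight $\lesssim1$. Each clique of the absorber has at most $r$ vertices in $R$, so the argument for~\eqref{eq:Clean} shows that it fails to be clean with probability $\lesssim1/n$. Thus the bad events at $R$ have total probability $\lesssim x$.

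Condition on no bad event occurring, and let $A$ be the union of $\bar A$ and the embedded absorbers. There are no collisions, so the absorbers are edge-disjoint from each other and from $X\cup\bar A$. Hence $X\cup A$ is divisible. By Lemma~\ref{lem:Random}(c), $\Delta(A)\lesssim xn$ with high probability.

Call a clique $Q$ \emph{blocked} if it is not clean or if a $0$-completion of $\{Q\}$ occurs. Call a set of at least two unblocked cliques a \emph{conflict} if it is an Erd\H{o}s configuration or if one of its $0$-completions occurs.

\medskip\noindent\emph{Proof of (A1).} Use the on sides of the absorbers for the pieces in~\eqref{eq:Pieces}, and the off sides of all other absorbers. This decomposes $A\cup(X\setminus Y)$. Suppose that the union of this decomposition with $\mc M$ contains an Erd\H{o}s configuration $F$. If $|F\cap\mc M|\ge2$, then $\mc M$ contains a conflict. If $|F\cap\mc M|=1$, then $\mc M$ contains a blocked clique. If $F\cap\mc M=\emptyset$, then $F$ uses at least two absorbers because their sides are sparse, so a bad event occurs. Each case is a contradiction.

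\medskip
Properties (A2)--(A5) concern polynomially many counts. It therefore suffices to bound each by Lemma~\ref{lem:Random}(b), with $\mc T$ the multiset of selections of the relevant completions. To estimate $\mu(\sigma)$, note that there are $O(1)$ choices for the parts hosted by $\sigma$. We may thus treat the cliques of those parts as given.

\medskip\noindent\emph{Proof of (A2).} By~\eqref{eq:Clean} we need only consider clean cliques. Let $\mc K$ consist of the clean members of $\mc K_e$, or of all clean cliques containing $e$. We count $0$-completions of $\{Q\}$ over all $Q\in\mc K$. Lemma~\ref{lem:Count}(c) gives $\mu(\emptyset)\lesssim x|\mc K|$.

For $\sigma\ne\emptyset$, let $Z$ be the union of the parts hosted by $\sigma$. What remains is a $1$-completion of $Z$ whose loose clique contains $e$. If $|Z|\ge2$, Lemma~\ref{lem:Count}(a) applies. If $|Z|=1$, then $e\not\subseteq V(Z)$ because $F$ is a packing, so Lemma~\ref{lem:Count}(b) applies. Hence $\mu(\sigma)\lesssim n^{s-1}$, and $\lesssim x|\mc K|+n^{s-1}$ members of $\mc K$ are blocked.

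\medskip\noindent\emph{Proof of (A3).} A conflict of size $k$ containing $t<k$ given cliques yields a $(k-t)$-completion of them that occurs. If $t\ge2$, then Lemma~\ref{lem:Count}(a) gives $\mu(\sigma)\lesssim n^{s(k-t)-1}$ for every $\sigma$.

If $t=1$, we may assume that the given clique is clean. It has $O(n^{s(k-1)})$ completions without parts. For the other completions, Lemma~\ref{lem:Count}(c) and (a) give $\mu(\sigma)\lesssim xn^{s(k-1)}$ for every $\sigma$.

\medskip\noindent\emph{Proof of (A4).} We count $1$-completions of $\{Q\}$ in which $V(F)$ contains a fixed vertex of $e\setminus Q$. Lemma~\ref{lem:Count}(b) and (a) give $\mu(\sigma)\lesssim n^{s-1}$ for every $\sigma$.

\medskip\noindent\emph{Proof of (A5).} We may assume that $Q_1$ and $Q_2$ are clean. We count pairs of $1$-completions, $F_1$ of $\{Q_1\}$ and $F_2$ of $\{Q_2\}$, with the same loose clique $Q$ and with consistent selections. The selection of a pair is the union of the two selections.

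Fix $\sigma$ and the completion $F_1$. Then $Q_2$ and $Q$ are given. By Lemma~\ref{lem:Count}(a), the choices of $F_2$ that use a root not yet fixed have remaining weight $\lesssim1/n$. There are $O(1)$ other choices of $F_2$. So in all cases $F_2$ contributes a factor $\lesssim1$.

If $\sigma\ne\emptyset$, then by symmetry we may consider only pairs in which $\sigma$ hosts a part of $F_1$. The choices of $F_1$ then have weight $\lesssim n^{s-1}$ by Lemma~\ref{lem:Count}(a). Hence $\mu(\sigma)\lesssim n^{s-1}$.

Now let $\sigma=\emptyset$. The pairs in which $F_2$ uses a root not used by $F_1$ have weight $\lesssim n^s\cdot n^{-1}$. Consider any other pair. Since $d(F_2\setminus\{Q_2\})>r\ge d(F_2)$, more than $r$ vertices of $Q_2$ lie in other cliques of $F_2$. Since $|Q_1\cap Q_2|<r$, one of them is a vertex $v\in Q_2\setminus Q_1$. This vertex lies in $Q$, or in $R^+$ for a root $R$ used by $F_1$. By Lemma~\ref{lem:Count}(b) and (d), such $F_1$ have weight $\lesssim n^{s-1}$. Hence $\mu(\emptyset)\lesssim n^{s-1}$, which completes the proof.
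\end{proof}

\section{Concluding Remarks and Further Directions}\label{s:Conclusion}

Theorem~\ref{thm:Main} shows that two thresholds are equal, but it does not determine their common value. That problem remains open even for $K_4$.

Delcourt, Kelly, and Postle~\cite{DKP} also propose that high girth decompositions should survive when each clique of the host is kept only with probability $p=\omega(n^{r-q}\log n)$. They state this for $r=2$, with a degree bound that has since been refuted~\cite{DHLP2}. Theorem~\ref{thm:Main} gives the correct asymptotic degree bound in the case $p=1$, for every $r$. We do not treat random sparsification here.

Finally, partite hosts such as those defining orthogonal arrays do not satisfy (H2). Theorem~\ref{thm:Booster} supplies boosters for that setting, but our argument would also need a partite form of Theorem~\ref{thm:Refined}.

\end{document}
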